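\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wk}{\rightharpoonup}
\newcommand{\stat}[2]{\par\medskip\noindent\textbf{#1.} \emph{#2}\par\medskip}
\newcommand{\pf}{\noindent\textbf{Proof.} }
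\newcommand{\qedsymb}{\hspace*{\fill}$\blacksquare$\par\medskip}

\begin{document}
\begin{center}
\Large\textbf{Invariance of white noise for the Benjamin--Ono\\
equation on the real line}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
By comparing two gauges for a pair of operators tied by a rank-one
commutation relation, we construct the Benjamin--Ono dynamics on the real
line with white noise initial data. The dynamics is a limit of smooth
periodic solutions in a logarithmically diverging Galilean frame. It is a
deterministic one-parameter group, and it preserves white noise.
\end{abstract}

\section{Introduction}
Conservation of the $L^2$ norm suggests that white noise is a statistical
equilibrium for many Hamiltonian wave equations. To prove this, one must
solve the equation with data that are very rough and, on the line, do not
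decay. For the Korteweg--de Vries equation this was done on the circle by
Quastel and Valk\'o \cite{QV} (see also \cite{Oh}), and on the line by
Killip, Murphy and Vi\c{s}an \cite{KMV}. For the cubic Schr\"odinger
equation on the circle see the recent preprint \cite{NLS}.

Less is known for the Benjamin--Ono (BO) equation
\be
\partial_t u=\partial_x\big(|D|u-u^2\big),\qquad D=-\ri\partial_x .
\label{BO}
\ee
It is well-posed in $H^s$ for $s>-1/2$ on the circle \cite{GKT} and on the
line \cite{KLV}, and on the circle also in a logarithmic refinement of
$H^{-1/2}$ \cite{GT}. White noise is not even locally in $H^{-1/2}$. The
invariant measures of \cite{Deng,DTV,Tz} live on the circle, inside the
well-posedness range. Tzvetkov \cite{Tz} renormalized the periodic flow in
Birkhoff coordinates and raised the problem of white noise data. To our
knowledge, no dynamics with such data has been constructed on the line,
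where Birkhoff coordinates are not available. The goal of this paper is to
construct it and to prove that it preserves white noise.

Let $\xi$ be the real centered Gaussian distribution on $\bR$ with
$\bE\la\xi,\psi\ra^2=2\pi\int\psi^2$ for real $\psi$. Every other intensity
is reached by the scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$. Data
with frequency cutoff $\Omega$ will be evolved by
\be
\partial_t v=\partial_x\big(|D|v-v^2\big)+2(\log\Omega)\,\partial_xv .
\label{RBO}
\ee
This is (\ref{BO}) in a moving frame, since $v(t,x-2t\log\Omega)$ solves
(\ref{BO}). So does $v-\log\Omega$. Our main results are theorems 11 and
12. They provide a group of measurable maps $U_t$ such that $U_t\xi$ is
white noise for every $t$. Moreover, $U_t\xi$ is obtained by periodizing
and truncating $\xi$, solving (\ref{RBO}), and removing first the
truncation and then the period.

The method has a parallel in the duality of Calogero--Moser--Sutherland and
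Ruijsenaars systems \cite{KKS,Ruij}, in the form given by Pusztai
\cite{Pusztai}. There two matrices obey a rank-one constraint, and putting
either of them in normal form gives canonical coordinates on the same
reduced space. The dynamics moves one matrix along a straight line, and it
is solved by restoring the normal form. The constraint makes the restoring
gauge transformation unique up to a phase. For BO the two matrices become
the position operator and the Lax operator. For regular data the straight
line is behind G\'erard's explicit formula \cite{Gerard}, and the canonical
dual coordinates are those of G\'erard and Kappeler \cite{GK}. We use the
latter only to obtain finite-dimensional invariant ensembles. Our main
observation is that uniqueness of the gauge transformation survives the
renormalization and needs no decay of the potential. We also use Tao's
gauge factor \cite{Tao}. The idea of defining a singular operator from the
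noise and one renormalized quadratic expression is borrowed from the theory
of the Anderson Hamiltonian \cite{AC}.

The paper is arranged as follows. Section 2 describes the straight line
flow and the class of potentials we work with. In section 3 we construct
the renormalized Lax operator and show that it determines the potential.
Section 4 treats Gibbs ensembles of finite-gap solutions. In section 5 we
compare the two gauges and obtain the flow. An appendix contains an
estimate on the tangent spaces of the finite-gap manifolds.

\section{Preliminaries}
We write $\la f,g\ra=\int f\bar g$, $\la x\ra=(1+x^2)^{1/2}$, and
$H^{s,\gamma}$ for the space with norm
$\|f\|_{s,\gamma}=\|\la x\ra^\gamma\la D\ra^sf\|_{L^2}$. Potentials are
real elements of $\cX=H^{-1,-1}$. Let $\cH\subset L^2(\bR)$ be the Hardy
space of the upper half-plane $\bC_+$, let $\Pi$ be the projection onto it,
and put $\Pi_-=1-\Pi$, $T_Ff=\Pi(Ff)$ and $\cH^k=\cH\cap H^{k,0}$.

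We use the following standard facts. The $H^{s,\gamma}$ form a complex
interpolation scale, with compact embeddings when both indices decrease.
For $|\gamma|<1/2$, the projection $\Pi$ and Mikhlin multipliers are
bounded on $H^{s,\gamma}$. A function whose $C^\alpha$ norm on $[x,x+1]$ is
$O(\la x\ra^\eps)$ multiplies $H^{s,\gamma}$ into $H^{s,\gamma-\eps}$ when
$|s|<\alpha<1$.

\subsection{The rank-one relation and the straight line flow}
Let $X$ be multiplication by $x$ on $\Dom X=\cH\cap H^{0,1}$. For
$w\in\bC_+$ put $m_w(x)=1/(x-\bar w)$. Then
\be
\la f,m_w\ra=2\pi\ri f(w),\qquad (X-\bar w)^{-1}f=m_wf,\qquad
(X^*-w)^{-1}f=\frac{f-f(w)}{x-w}.
\ee
In particular $X^*y-xy$ is a constant for every $y\in\Dom X^*$. For bounded
real $u$ the Lax operator $L_u=D-T_u$ is self-adjoint on $\cH^1$. Since
$Dm_w=\ri m_w^2$ and $\Pi(m_wF)-m_w\Pi F\in\bC m_w$ for $F\in L^2$, we have
the rank-one relation
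\be
L_u(m_wf)-m_wL_uf-\ri m_w^2f\in\bC\,m_w .
\label{rank1}
\ee
We also put $\mu_R=\ri R\,m_{\ri R}$, which tends to $1$ as $R\to\infty$.
The next statement is a version of \cite{Gerard} for periodic solutions
viewed on the line.

\stat{Proposition 1}{Let $u$ be a smooth spatially periodic solution of
(\ref{BO}), of any mean. There are unitary operators $W=W(t)$ on $\cH$ with
$L_{u(t)}=WL_{u(0)}W^*$ and the following properties. A vector $f\in\cH^1$
lies in $\Dom X$ if and only if $Wf$ does, and then
\be
XWf=W(X-2tL_{u(0)})f .
\label{line}
\ee
For $t\neq0$ and $z\in\bC_+$ the vector $y=W^*m_z\in\cH^1$ satisfies
\be
L_{u(0)}\,y=\frac{x-\bar z}{2t}\,y+\mathrm{const}.
\label{defect}
\ee}

\pf Write $L=L_{u(t)}$, and let $u_+$ be the part of $u$ with positive
frequencies. The operator $A=\ri(T_{|D|u}-T_u^2)$ is skew-adjoint and
bounded on each $\cH^k$. The Lax equation $\partial_tL=[A,L]$ of \cite{GK}
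uses only $[D,T_F]=T_{DF}$ and the rule $T_FT_G=T_{FG}$ for analytic $G$ or
$\bar F$, so it holds on the line. Let $\partial_tY=AY$, $Y(0)=1$, and put
$W=Y\exp(\ri tL_{u(0)}^2)$. Then $W$ is unitary, preserves each $\cH^k$ and
intertwines the Lax operators. On $\cH^2$ we have $\partial_tW=MW$, where
\be
M=A+\ri L^2=\ri D^2-2\ri DT_u+2\ri(Du_+)=-\ri D^2+2\ri DL+2\ri(Du_+).
\label{M}
\ee
For $m=m_w$, the two facts preceding (\ref{rank1}) give $\ri[m,D^2]=2mDm$
and $[m,DT_u]=-\ri mT_um$. Hence $[m,M]=2mLm$. As
$x\mu_R=\ri R+R^2m_{\ri R}$, we obtain
\[
W^*x\mu_RWf-x\mu_Rf=-2\int_0^tW^*\mu_RL\mu_RWf\,\dd t'
\]
for $f\in\cH^2$, and by density for $f\in\cH^1$. The right side tends to
$-2tL_{u(0)}f$, and $x\mu_Rf$ converges exactly when $f\in\Dom X$. This
proves the first claim. Pairing (\ref{line}) with $m_z$ gives
$\la Xf,y\ra=\la f,2tL_{u(0)}y+\bar zy\ra$ on $\cH^1\cap\Dom X$, which is a
core for $X$. This is (\ref{defect}).
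\qedsymb

\subsection{Tame potentials}
Fix a smooth real $\chi$ that equals $0$ on $(-\infty,1]$ and $1$ on
$[2,\infty)$. To a potential $u$ we attach
\be
a=D^{-1}\chi(D)u,\qquad \phi=2\im a,\qquad
\theta=e^{-\ri\phi}=e^{\bar a-a},\qquad u^\flat=u-\phi' .
\ee
Thus $u^\flat$ has frequencies in $[-2,2]$, and
$D-u=\bar\theta D\theta-u^\flat$ as operators. A \emph{smooth pair}
$(u,\Omega)$ consists of a bounded potential with bounded derivatives of
all orders and a number $4\le\Omega<\infty$. Its renormalized Lax operator
is $\Lambda=L_u+\log\Omega$.

Put $p=10$. Given positive numbers $C=(C_1,C_2,\dots)$, let $\cK^\infty(C)$
be the set of smooth pairs with the following two properties.
\begin{itemize}
\item[(T1)] For all $j\ge1$ and $x\in\bR$, with $\eps=1/(4j)$,
\[
|u^\flat(x)|+e^{|a(x)|}
+\sup_{0<|y|\le1}\frac{|a(x+y)-a(x)|}{|y|^{1/2-\eps}}\le C_j\la x\ra^\eps .
\]
\item[(T2)] For all $K\in\{4,8,16,\dots\}$, real
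$b\in C_c^\infty((\frac12,2))$ and $\psi\in H^{p,p}$,
\[
\Big|\int\Big(K^{-1}|b(D/K)u|^2-\int_0^{\Omega/K}b^2\Big)\psi\,\dd x\Big|
\le C_1K^{-1/8}\|b\|_{p,0}^2\|\psi\|_{p,p}.
\]
\end{itemize}
The closure $\cK(C)$ of this set in $\cX\times[4,\infty]$ is compact, and
(T1), (T2) hold on it. We call $u$ \emph{tame} if $(u,\infty)\in\cK(C)$ for
some $C$. An \emph{approximating sequence} for $u$ is a sequence
$(u^n,\Omega_n)$ in a single $\cK^\infty(C)$ that converges to
$(u,\infty)$. Along it, $a^n\to a$ locally in $C^\alpha$ for $\alpha<1/2$,
and $u^{n\flat}\to u^\flat$ locally uniformly.

\section{The renormalized Lax operator}
In this section implied constants are uniform on $\cK(C)$, and $\eps>0$ is
arbitrarily small. A superscript $n$ refers to an approximating sequence.

\subsection{The quadratic form}
\stat{Lemma 2}{Let $b,K$ be as in (T2) and $\Delta=b(\pm D/K)$. For
$f,g\in H^{p,p}$,
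\[
\Big|K\la\Delta(\theta f),\Delta(\theta g)\ra
-\la f,g\ra\int_0^{\Omega/K}\frac{b(\omega)^2}{\omega^2}\,\dd\omega\Big|
\lesssim K^{-1/8}\|b\|_{p,0}^2\|f\|_{p,p}\|g\|_{p,p}.
\]}

\pf Normalize the three norms to $1$. The convolution kernel of $\Delta$
has integral zero and is $O(K\la Ky\ra^{-p})$. With
$\delta=\phi(x-y)-\phi(x)$ we have
\[
(\theta f)(x-y)-(\theta f)(x)(1-\ri\delta)
=\theta(x-y)\big(f(x-y)-f(x)\big)
+(\theta f)(x)\big(e^{-\ri\delta}-1+\ri\delta\big),
\]
and $|\delta|\lesssim\la x\ra^\eps|y|^{1/2-\eps}$ by (T1). Therefore
\[
\|\Delta(\theta f)+\ri\theta f\Delta\phi\|\lesssim K^{-1+2\eps},\qquad
\|f\Delta\phi\|\lesssim K^{-1/2+\eps}.
\]
Since $|\theta|=1$, the first term in the lemma equals
$\int K|\Delta\phi|^2f\bar g+O(K^{-1/2+3\eps})$. Finally
$K|\Delta\phi|^2=K^{-1}|\tilde b(D/K)u|^2$ with
$\tilde b(\omega)=b(\omega)/\omega$, so (T2) applies.
\qedsymb

Choose a real $\beta\in C_c^\infty((\frac12,2))$ with
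$\sum_{K\in2^{\mathbb Z}}\beta(\omega/K)^2=1$ for $\omega>0$. Put
$\beta_0=1-\sum_{K\ge4}\beta(\cdot/K)^2$, and define $c_*$ by
$\int_0^\Omega(1-\beta_0)\,\dd\omega/\omega=\log\Omega+c_*$ for
$\Omega\ge4$. Let $\Delta_K=b(-D/K)$ with $b=\omega^{1/2}\beta$. Let
$J_K=\varrho(D/K)$, where $\varrho$ is smooth, equals $0$ below $-1/4$ and
equals $1$ above $-1/8$. Note that $J_K$ is the identity on $\cH$. We
define the Hermitian forms
\begin{align}
B_K(f,g)&=K\la\Delta_K(\theta J_Kf),\Delta_K(\theta J_Kg)\ra
-\la f,g\ra\int_0^{\Omega/K}\beta^2\,\frac{\dd\omega}{\omega},\\
B(f,g)&=\la(u^\flat+c_*)f,g\ra+\la|D|\beta_0(|D|)\Pi_-(\theta f),\theta g\ra
+\sum_{K\ge4}B_K(f,g).
\end{align}

\stat{Lemma 3}{For every $s>0$ the form $B$ is uniformly bounded on
$H^{s,s}$, and $B^n(f,g)\to B(f,g)$ for $f,g\in H^{s,s}$. Moreover,
\be
\|\Pi_-(\theta f)\|\lesssim\|f\|_{-1/4,1/8}\qquad(f\in\cH\cap H^{0,1/8}).
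\label{hankel}
\ee}

\pf Split $\theta=\theta^<+\theta^>$ by a smooth low-pass filter, with
$\theta^<$ having frequencies in $[-K/8,K/8]$. By (T1),
$|\theta^>|\lesssim K^{-1/2+\eps}\la x\ra^\eps$. Since
$\Delta_K(\theta^<J_Kf)=0$, the norm of $B_K$ on $H^{0,\eps}$ is
$O(K^{2\eps})$. By lemma 2 and $\|(1-J_K)f\|\lesssim K^{-p}\|f\|_{p,0}$,
its norm on $H^{p,p}$ is $O(K^{-1/8})$. Interpolate with parameter
$\vartheta=s/(2p)$, where we may assume $s<1$, and take
$\eps<\vartheta/32$. The norm of $B_K$ on $H^{s,s}$ is then
$O(K^{-\vartheta/16})$, which is summable. Each term of $B^n(f,g)$
converges by dominated convergence.

If $f_K$ is the dyadic piece of $f\in\cH$ with frequencies in $[K/2,2K]$,
then $\Pi_-(\theta^<f_K)=0$. Hence
$\|\Pi_-(\theta f_K)\|\lesssim K^{-3/8}\|f_K\|_{0,1/8}
\lesssim K^{-1/8}\|f\|_{-1/4,1/8}$. Summing, and using $|\theta|=1$ for the
low frequencies, gives (\ref{hankel}).
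\qedsymb

Put $T=T_\theta$ and $VF=e^a\,\Pi(e^{-\bar a}F)$. For $|s|,|\gamma|<1/2$
the operator $V$ maps $H^{s,\gamma}$ to $H^{s,\gamma-\eps}$. For smooth
pairs $e^{\pm a}$ are bounded and analytic in $\bC_+$, so $V=T^{-1}$ on
$\cH$. By continuity, on all of $\cK(C)$ the operator $V$ maps
$\cH\cap H^{0,\gamma}$ into $\cH$ for $\gamma>0$, and $TV=VT=1$ there. Let
\[
\cG=\cH\cap H^{1/2,0}\cap H^{0,1/4},\qquad \cE=H^{1/16,1/16},\qquad
\cQ=V\cG .
\]
The space $\cQ$ is dense in $\cH$, as one sees by approximating $Tf$ in
$H^{0,1/4}$. On $\cQ$ we define the Hermitian form
\be
q(f,g)=\la DTf,Tg\ra-B(f,g).
\ee
For a smooth pair, splitting $\la D(\theta f),\theta g\ra$ into positive
and negative frequencies shows that $q(f,g)=\la\Lambda f,g\ra$.

By interpolation $\cG\subset H^{1/8,3/16}$, and this embeds compactly in
$H^{1/16,1/8}$, which $V$ maps into $\cE$. Hence
$\|VF\|_\cE\le\eta\|F\|_\cG+O_\eta(\|F\|)$ for every $\eta>0$. With a large
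constant $A_0$ we get
\be
\|F\|_\cG^2\lesssim q(VF,VF)+A_0\|F\|_{0,1/4}^2 .
\label{coer}
\ee
Also, if $F^n\wk F$ weakly in $\cG$ and $F'\in\cG$, then
\be
V^nF^n\to VF\ \text{ in }\cE,\qquad q^n(V^nF^n,V^nF')\to q(VF,VF').
\label{conv}
\ee
The next lemma controls the unknown coefficient in (\ref{rank1}).

\stat{Lemma 4}{Fix $w\in\bC_+$. For a pair in $\cK^\infty(C)$, suppose that
$f\in\cH^1\cap\Dom X$ and $\Lambda f=r+\alpha m_w$ with $\alpha\in\bC$.
Then $|\alpha|+\|Tf\|_\cG\lesssim\|r\|+\|f\|_{0,1}$.}

\pf We have $m_w\in\cG$ and $Vm_w=e^{a-\overline{a(w)}}m_w$. Thus
$|\la m_w,Vm_w\ra|=\pi/\im w$. Pairing the equation with $Vm_w$ gives
$|\alpha|\lesssim\|r\|+\|Tf\|_\cG$. Pairing it with $f$ and using
(\ref{coer}) gives
$\|Tf\|_\cG^2\lesssim(\|r\|+|\alpha|)\|f\|+\|f\|_{0,1}^2$. The two
inequalities imply the claim.
\qedsymb

\subsection{Local solutions and self-adjointness}
The Hardy space admits no compactly supported cutoffs, so we localize with
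the $m_w$. Let $u$ be tame, $y\in\cH$ and $r\in(x+\ri)\cH$. We write
$\Lambda y\doteq r$ if, for every $w\in\bC_+$ with rational coordinates, we
have $m_wy\in\cQ$ and there is $\alpha\in\bC$ such that
\be
q(m_wy,g)=\la m_wr+\ri m_w^2y+\alpha m_w,\,g\ra\qquad(g\in\cQ).
\label{local}
\ee
This relation is linear in $(y,r)$ and depends only on $u$.

\stat{Lemma 5}{(i) Suppose that $y^n\in\cH^1$ and
$\Lambda^ny^n=r^n+\mathrm{const}$, and that $y^n\wk y$ and
$m_\ri r^n\wk m_\ri r$ in $\cH$. Then $\Lambda y\doteq r$.
(ii) For $\tau\in\bR$ and $\zeta\in\bC\setminus\bR$, the solutions of
$\Lambda y\doteq(\tau x+\zeta)y$ form a space of dimension at most one.}

\pf (i) By (\ref{rank1}), equation (\ref{local}) holds for each $n$. By
lemma 4, the coefficients $\alpha^n$ are bounded, and so are the vectors
$T^n(m_wy^n)$ in $\cG$. Pass to a subsequence and use (\ref{conv}).

(ii) Choose $w$ with $\im w>1/|\im\zeta|$. It suffices to show that a
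solution with $y(w)=0$ vanishes. Take $g=m_wy$ in (\ref{local}). The term
with $\alpha$ drops out because $g(w)=0$, while $q(g,g)$ and $\la xg,g\ra$
are real. The imaginary part gives
$|\im\zeta|\,\|g\|^2\le|\la m_wg,g\ra|\le\|g\|^2/\im w$. Hence $g=0$.
\qedsymb

We call a tame $u$ \emph{regular} if $\Lambda y\doteq\pm\ri y$ implies
$y=0$. Part (ii) below is a familiar argument from the theory of ergodic
operators \cite{PF}.

\stat{Theorem 6}{(i) For each regular $u$ there is a self-adjoint operator
$\Lambda_u$ on $\cH$ such that $\Lambda^n\to\Lambda_u$ in the strong
resolvent sense along every approximating sequence.
(ii) If a random potential $u$ has a translation invariant law, and
$(u,\infty)$ lies almost surely in a fixed countable union of sets
$\cK(C)$, then $u$ is almost surely regular.}

\pf (i) For $r\in\cH$, every weak limit point of $(\Lambda^n\mp\ri)^{-1}r$
solves $\Lambda y\doteq\pm\ri y+r$. By regularity the solution $y=G_\pm r$
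is unique. So the resolvents converge weakly to $G_\pm$, and $G_+^*=G_-$.
Uniqueness also gives $G_+-G_-=2\ri G_+G_-=2\ri G_-G_+$. The approximating
resolvents satisfy the same identities, whence
$\|(\Lambda^n\mp\ri)^{-1}r\|\to\|G_\pm r\|$, and the convergence is strong.
If $G_\pm r=0$, then (\ref{local}) shows that $r$ is constant, so $r=0$.
Thus $G_\mp$ has dense range, and the Trotter--Kato theorem
\cite[Theorem VIII.22]{RS} applies.

(ii) Fix the sign, and let $E$ be the event that a nonzero solution $y$
exists. On $E$ the probability density $\rho_u=|y|^2/\|y\|^2$ is unique by
lemma 5. Equation (\ref{local}) amounts to countably many Borel conditions
on $(u,y)$, so $E$ and the integrals of $\rho_u$ are universally
measurable. The construction commutes with integer translations. Hence
$\bE\big[1_E\int_j^{j+1}\rho_u\big]$ is independent of $j\in\mathbb Z$.
These numbers add up to the probability of $E$, which must therefore be
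zero.
\qedsymb

\subsection{Recovering the potential}
The formula $L_u=D-T_u$ is lost in the renormalization, so the following
statement needs a proof.

\stat{Theorem 7}{A regular potential $u$ is determined by the operator
$\Lambda_u$.}

\pf Let $\cD$ be the span of the vectors $m_wy$, with $y\in\Dom\Lambda_u$
and $w$ rational. It depends only on $\Lambda_u$.

\emph{Step 1: $\cD\subset\cQ\cap\Dom\Lambda_u$, and
$q(f,f)=\la\Lambda_uf,f\ra$ on $\cD$.} Suppose that $f^n\wk f$, with
$\|f^n\|_{0,1}$ and $\|\Lambda^nf^n\|$ bounded. Strong resolvent
convergence gives $f\in\Dom\Lambda_u$ and $\Lambda^nf^n\wk\Lambda_uf$.
Lemma 4 and (\ref{conv}) give $f\in\cQ$ and
$q(f,\cdot)=\la\Lambda_uf,\cdot\ra$. By (\ref{rank1}) and lemma 4, this
applies to $f^n=m_w(\Lambda^n+\ri)^{-1}r$.

\emph{Step 2: each $f\in\cQ$ is a limit in $\cE$ of vectors $f_j\in\cD$
with $q(f_j,f_j)\to q(f,f)$.} For $r\in\cH$ let $F\in\cG$ solve
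\[
q(VF,VF')+A_0\la\la x\ra^{1/2}F,F'\ra=\la r,F'\ra\qquad(F'\in\cG).
\]
By (\ref{coer}) such $F$ exist, are unique, and form a dense subset of
$\cG$. So it is enough to treat $f=VF$. The solutions $F^n$ of the
approximating problems converge weakly to $F$ by (\ref{conv}). For
$f^n=V^nF^n$ the distribution
$\Lambda^nf^n=T^{n*}\Pi(r-A_0\la x\ra^{1/2}F^n)$ is bounded in
$H^{0,-1/4}$. Hence $m_wf^n\in\cH^1$, and (\ref{rank1}) and lemma 4 bound
$\Lambda^n(m_wf^n)$ in $\cH$. By step 1, $m_wf\in\Dom\Lambda_u$. Thus
$f_j=\mu_j^2f\in\cD$, and $f_j\to f$ in $\cE$. Moreover,
\[
Tf_j=\mu_j^2\,Tf+\Pi\big(\mu_j^2\,\Pi_-(\theta f)\big).
\]
The last term tends to zero in $L^2$. It lies in the span of $m_{\ri j}$
and $m_{\ri j}^2$, on which $D$ has norm $O(1/j)$. Therefore $Tf_j\to Tf$
in $H^{1/2,0}$, as required.

\emph{Step 3: an inversion formula.} Let $g$ have Fourier transform in
$C_c^\infty((0,\infty))$. For $0<\delta<1$ and large $\kappa$ put
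\[
E(\kappa,\delta)=\inf\big\{\la\Lambda_uf,f\ra+\kappa\|f-g\|^2:\
f\in\cD,\ \|f-g\|_\cE<\delta\big\}.
\]
By steps 1 and 2 we may replace $\cD$ by $\cQ$ and the functional by
\[
\la DTf,Tf\ra+\kappa\|Tf-Tg\|^2+\kappa\|\Pi_-(\theta(f-g))\|^2-B(f,f).
\]
The sum of the first two terms is at least
$I_\kappa=\la\kappa D(D+\kappa)^{-1}Tg,Tg\ra$. Equality holds at
$f=g-Ve_\kappa\in\cQ$, where $e_\kappa=D(D+\kappa)^{-1}Tg$. Since
$Tg\in H^{3/8,1/4}$, we have $\|e_\kappa\|_{s,1/4}\lesssim\kappa^{s-3/8}$
for $|s|\le1/4$. So $Ve_\kappa\to0$ in $\cE$, and by (\ref{hankel}) the
third term is $O(\kappa^{-1/4})$ at this $f$. Consequently
\be
\limsup_{\kappa\to\infty}|E(\kappa,\delta)-I_\kappa+B(g,g)|\lesssim\delta .
\label{env}
\ee

For a smooth pair,
$I_\kappa-B(g,g)=\la\Lambda g,g\ra-\la D^2(D+\kappa)^{-1}Tg,Tg\ra$.
Decompose the last term dyadically. The part with $\beta_0$ is
$O(1/\kappa)$. To the other parts apply lemma 2 with
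$b=\omega\beta(\omega)(\omega+\kappa/K)^{-1/2}$, for which
$\|b\|_{p,0}^2\lesssim\min(1,K/\kappa)$. Their sum is
$\|g\|^2\log(1+\Omega/\kappa)+O(\kappa^{-1/8})$. Hence
\[
I_\kappa-B(g,g)=\la(D-u)g,g\ra
+\|g\|^2\log\frac{\kappa\Omega}{\kappa+\Omega}+O(\kappa^{-1/8}),
\]
uniformly on $\cK^\infty(C)$. Passing to the limit along an approximating
sequence and using (\ref{env}), we find
\be
\la(D-u)g,g\ra=\lim_{\delta\to0}\,\limsup_{\kappa\to\infty}
\big(E(\kappa,\delta)-\|g\|^2\log\kappa\big).
\label{inv}
\ee
By polarization $\Lambda_u$ determines the pairing of $u$ with all products
$g\bar g'$ of such functions. These span a dense subspace of the Schwartz
space.
\qedsymb

\section{Gibbs ensembles of finite-gap solutions}
\subsection{The ensembles and integration by parts}
Let $0<h\le1$, $\ell=2\pi/h$, $N\ge1$ and $\Omega=hN$. Let $\cV_N$ be the
set of polynomials $Q$ of degree at most $N$ with $Q(0)=1$ and no zeros in
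the closed unit disc. Define $c_k$, $Z_k$ and an $\ell$-periodic potential
$u$ by
\be
-\log Q(z)=\sum_{k\ge1}\frac{c_kz^k}{\sqrt k},\qquad Z_k=\sqrt{hk}\,c_k,
\qquad u=\sqrt h\sum_{k\ge1}\big(Z_ke^{\ri hkx}+\bar Z_ke^{-\ri hkx}\big).
\label{fg}
\ee
The map $Q\mapsto(c_k)\in\ell^2$ is an injective holomorphic immersion, so
it makes $\cV_N$ a K\"ahler manifold. Put $\cM=\sum|Z_k|^2$.

We quote the following from G\'erard and Kappeler
\cite[Theorem 1 and sections 7, 8]{GK}, rescaled to period $\ell$. The
potentials (\ref{fg}) with $\deg Q=N$ form a manifold invariant under
(\ref{BO}). There are coordinates
$(\zeta_1,\dots,\zeta_N)\in\bC^{N-1}\times\bC^*$ on it with
\[
\sum_k\dd c_k\wedge\dd\bar c_k=\sum_n\dd\zeta_n\wedge\dd\bar\zeta_n,\qquad
\sum_kk|c_k|^2=\sum_nn|\zeta_n|^2 .
\]
The flow rotates each $\zeta_n$ at a rate that depends only on
$|\zeta_1|,\dots,|\zeta_N|$.

Thus $e^{-\cM}\dd\mathrm{vol}$ is Gaussian in the dual coordinates
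$\zeta_n$. Let $\nu_{h,N}$ be its normalization, regarded as a law of $u$.
It is invariant under (\ref{BO}) and under translations, hence under
(\ref{RBO}). Under it $\cM$ has the Gamma law of mean $N$. Let $P=(P_{kl})$
be the orthogonal projection of $\ell^2$ onto the tangent space of $\cV_N$,
and let $P^0$ be the projection onto the first $N$ coordinates. The next
identity is of the kind used in Stein's method.

\stat{Lemma 8}{Let $G$ be a smooth function of finitely many $Z_l,\bar Z_l$
that grows at most polynomially together with its gradient. Under
$\nu_{h,N}$,
\be
\bE[Z_kG]=\sum_l\bE\big[\tau_{kl}\,\partial G/\partial\bar Z_l\big],\qquad
\tau_{kl}=\sqrt{l/k}\,P_{kl}.
\label{stein}
\ee}

\pf The ambient gradient of $\cM$ is $2h(kc_k)_k$. It is tangent to
$\cV_N$, since $(kc_k)_k$ generates $Q(z)\mapsto Q(e^sz)$. Hence
$\nabla\cM\cdot\nabla c_k=2hkc_k$. The function $c_k$ is holomorphic on a
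K\"ahler manifold, so it is harmonic, and
$\nabla c_k\cdot\nabla G=2\sum_lP_{kl}\,\partial G/\partial\bar c_l$.
Green's formula with the weight $e^{-\cM}$ now gives (\ref{stein}).

There is no boundary term. Indeed,
$\sup_{|z|\le1}|\log Q|\le2(\cM/h)^{1/2}$, so $\cM$ is proper on $\cV_N$. A
cutoff depending on $\cM/R$ produces an error $O(R^{-1}\bE|c_kG|)$, which
tends to zero.
\qedsymb

Write $I_K=\{k:K/2<hk<2K\}$. The block of $\tau$ on $I_K$ has norm at most
$2$. For $Y=\sum_{k\in I_K}\alpha_kZ_k$, taking $G=Y^{j-1}\bar Y^j$ gives
$\bE|Y|^{2j}\le2j\|\alpha\|^2\,\bE|Y|^{2j-2}$. Therefore
\be
(\bE|Y|^j)^{1/j}\lesssim\sqrt j\,\|\alpha\|_{\ell^2}\qquad(j\ge2),
\label{subg}
\ee
with an absolute constant. Translation invariance and (\ref{stein}) also
give
\be
\bE Z_kZ_l=0,\qquad \bE Z_k\bar Z_l=\delta_{kl}\,\bE P_{kk}\le1 .
\label{orth}
\ee

\subsection{Tameness and the white noise limit}
By lemma A1 we can choose $N(h)$ so that $N\ge N(h)$ implies
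\[
\Omega\ge4,\qquad 1+\log N\le\Omega^{1/4},\qquad
\bE(1-P_{kk})\le\frac{\Omega^{1/4}}{N-k+1}\quad(k\le N).
\]
We call such $(h,N)$ \emph{admissible}. The squared norm of the $k$th
column of $P-P^0$ is $1-P_{kk}$ for $k\le N$ and $P_{kk}$ for $k>N$. Since
$P$ has trace $N$, we have $\sum_{k>N}P_{kk}=\sum_{k\le N}(1-P_{kk})$. It
follows that
\be
\bE\sum_{k,l\in I_K}|P_{kl}-P^0_{kl}|^2\le
\begin{cases}4K\Omega^{-3/4},&K\le\Omega/4,\\ 4K^{1/2},&K>\Omega/4.\end{cases}
\label{HS}
\ee

Let $\xi^\ell$ be the periodic extension of $\xi|_{[-\ell/2,\ell/2)}$ with
its mean removed. Let $\xi^{\ell,N}$ be its truncation to the frequencies
$hk$ with $|k|\le N$. It has the form of $u$ in (\ref{fg}), with
independent standard complex Gaussians $Z_1,\dots,Z_N$ and $Z_k=0$ for
$k>N$. So it satisfies (\ref{stein}) with $P=P^0$.

\stat{Proposition 9}{(i) For every $\delta>0$ there is $C$ such that, for
all admissible $(h,N)$, we have $(u,\Omega)\in\cK^\infty(C)$ with
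probability at least $1-\delta$. This holds both for $u$ of law
$\nu_{h,N}$ and for $u=\xi^{\ell,N}$.
(ii) Let $\Omega\to\infty$ through admissible pairs. Then $\nu_{h,N}$
converges weakly on $\cX$ to the law of $\xi$ if $h\to0$, and to the law of
$\xi^\ell$ if $h$ is fixed.}

\pf (i) All constants here are independent of $h$ and $N$. For
$K\in2^{\mathbb Z}$ let $u_K=b(D/K)u$, with $b$ a fixed bump function on
$(\frac12,2)$. By (\ref{subg}), the $L^j$ norms of $u_K(x)$ and
$K^{-1}u_K'(x)$ are $O(\sqrt{jK})$. By Sobolev's inequality, that of
$\sup_{[0,1]}|u_K|$ is $O(\sqrt{jK}(1+K)^{1/j})$. Sum over $K$. On a unit
interval, $\sup|u^\flat|$ and the $C^{1/2-\eps}$ norm of $a$ then have
bounded moments of all orders, and $\sup|a|$ is sub-Gaussian. Stationarity,
Markov's inequality and a union bound give (T1).

For (T2), consider
\[
K^{-1}\int b(D/K)u\;\overline{b'(D/K)u}\;\psi\,\dd x
=\sum_{k,l\in I_K}A_{kl}Z_k\bar Z_l,\qquad
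A_{kl}=\frac hK\,b\Big(\frac{hk}K\Big)b'\Big(\frac{hl}K\Big)\hat\psi(hl-hk).
\]
Here $b,b'$ are real with unit $C^1$ norms, $\|\psi\|_{0,1}=1$, and
$\hat\psi(\omega)=\int\psi e^{-\ri\omega x}\dd x$. Then
$\sum|A_{kl}|^2\lesssim1/K$, and
$\sum_{k\le N}A_{kk}=\int\psi\cdot\int_0^{\Omega/K}bb'+O(1/K)$. Put
$Y=\sum A_{kl}(Z_k\bar Z_l-P^0_{kl})$ and $\rho_k=\sum_lA_{kl}\bar Z_l$.
Applying (\ref{stein}) to $G=\bar Z_l\bar Y$ gives
\[
\bE|Y|^2=\bE\Big[\bar Y\sum A_{kl}(\tau_{kl}-P^0_{kl})\Big]
+\bE\sum\rho_k\tau_{kl}\bar\rho_l .
\]
By (\ref{orth}), (\ref{HS}) and the Cauchy--Schwarz inequality,
$\bE|Y|^2\lesssim K^{-1/2}$.

Now sum this bound, with its homogeneity restored, over $b,b'$ in an
orthonormal basis of $H_0^p(\frac12,2)$ and $\psi$ in an orthonormal basis
of $H^{p,p}$. The embeddings of these spaces into $H^2(\frac12,2)$ and
$H^{0,1}$ are Hilbert--Schmidt. So the norm of the trilinear form that
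underlies (T2) has second moment $O(K^{-1/2})$. A union bound over dyadic
$K$ gives (T2).

(ii) The laws are tight by (i). It remains to find the limit law of
$Y=\la u,\psi\ra$ for real Schwartz $\psi$. By (\ref{orth}) we may assume
that $\hat\psi\in C_c^\infty(\bR\setminus\{0\})$. Then
$Y=2\operatorname{Re}\sum\alpha_kZ_k$ with
$\alpha_k=\sqrt h\,\hat\psi(-hk)$, and (\ref{stein}) gives
\[
\frac{\dd}{\dd s}\bE e^{\ri sY}
=-2s\,\bE\Big[e^{\ri sY}\operatorname{Re}\sum\alpha_k\tau_{kl}\bar\alpha_l\Big].
\]
By the column estimate behind the first case of (\ref{HS}), the sum differs
from $\|\alpha\|^2$ by a quantity that tends to zero in $L^1$. Hence the
limit is centered Gaussian with variance $\lim2\|\alpha\|^2$. This equals
$2\pi\int\psi^2$ if $h\to0$, and $\bE\la\xi^\ell,\psi\ra^2$ if $h$ is
fixed.
\qedsymb

Since the sets $\cK(C)$ are closed, proposition 9 and theorem 6 show that
$\xi$ and $\xi^\ell$ are almost surely regular. In particular,
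$\Lambda_\xi$ is a well-defined random self-adjoint operator.

\section{Uniqueness of the gauge and the white noise flow}
Let $t\neq0$. We call $(u,\eta)$ a \emph{$t$-pair} if there are $t_n\to t$
and smooth periodic solutions $v^n$ of (\ref{RBO}), with
$\Omega=\Omega_n$, such that $(v^n(0),\Omega_n)$ and $(v^n(t_n),\Omega_n)$
are approximating sequences for $u$ and $\eta$. The periods are arbitrary.

\stat{Theorem 10}{For regular $u$ there is at most one regular $\eta$ such
that $(u,\eta)$ is a $t$-pair. It satisfies $\Lambda_\eta=W\Lambda_uW^*$,
where $W$ is unitary and, for every $z\in\bC_+$, the vector $W^*m_z$ spans
the solution space of
\be
\Lambda y\doteq\frac{x-\bar z}{2t}\,y
\label{dual}
\ee
for the potential $u$.}

\pf Let $W^n$ be given by proposition 1 for $v^n-\log\Omega_n$ at time
$t_n$. Write $\Lambda^n$ and $\tilde\Lambda^n=W^n\Lambda^nW^{n*}$ for the
operators at times $0$ and $t_n$. Passing to a subsequence, assume that
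$W^n\to W$ in the weak operator topology.

For $r\in\cH$ put $f^n=m_\ri(\Lambda^n+\ri)^{-1}r$. These vectors converge
to $f=m_\ri(\Lambda_u+\ri)^{-1}r$, and such $f$ are dense in $\cH$. Both
$Xf^n$ and $\Lambda^nf^n$ are bounded, the latter by (\ref{rank1}) and
lemma 4. Hence $\tilde\Lambda^nW^nf^n$ is bounded, and by (\ref{line}) so
is $XW^nf^n$. Lemma 4 and (\ref{conv}), applied at time $t_n$, show that
$W^nf^n$ is precompact. Thus $W^n\to W$ strongly. Exchanging the two times
gives $W^{n*}\to W^*$ strongly. So $W$ is unitary, and
$\Lambda_\eta=W\Lambda_uW^*$ by theorem 6.

By (\ref{defect}) and lemma 5, the nonzero vector $W^*m_z$ spans the
solutions of (\ref{dual}). Suppose that $(u,\eta')$ is another such
$t$-pair, with unitary operator $W'$. Then $W^*m_z=c(z)W'^*m_z$ for some
scalars $c(z)$. Taking inner products and using $\la m_z,m_{z'}\ra\neq0$,
we get $c(z)\overline{c(z')}=1$ for all $z,z'$. Hence $c$ is a constant
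phase. The $m_z$ are total in $\cH$, so $\Lambda_\eta=\Lambda_{\eta'}$, and
theorem 7 gives $\eta=\eta'$.
\qedsymb

Whenever this $\eta$ exists we denote it by $U_tu$, and we put $U_0u=u$.
Theorem 10 contains a solution algorithm. One solves (\ref{dual}) and
normalizes the solutions to have the Gram matrix of the $m_z$. This
determines $W$ up to a phase, and (\ref{inv}) applied to $W\Lambda_uW^*$
returns $U_tu$.

We shall use an elementary consequence of Lusin's theorem. If $Y_n\to Y$ in
probability and $(Y_n,Y_n')\to(Y,F(Y))$ in law, with $F$ measurable, then
$Y_n'\to F(Y)$ in probability.

\stat{Theorem 11}{For every $t\in\bR$, the potential $U_t\xi$ is almost
surely defined, is a measurable function of $\xi$, and is again white
noise. For all $s,t\in\bR$ we have $U_sU_t\xi=U_{s+t}\xi$ almost surely.
The map $t\mapsto U_t\xi\in\cX$ is continuous in probability. The same
statements hold for $\xi^\ell$ and its law.}

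\pf Take admissible $(h_n,N_n)$ with $h_n\to0$ and $\Omega_n\to\infty$. Let
$v^n$ solve (\ref{RBO}) with initial law $\nu_{h_n,N_n}$, and let
$t_n\to t\neq0$. We claim that
\be
(v^n(0),v^n(t_n))\longrightarrow(\xi,U_t\xi)\quad\text{in law.}
\label{joint}
\ee
Both components have the law $\nu_{h_n,N_n}$. By proposition 9 the joint
laws are tight, and each limit point $\nu$ has white noise marginals.

Given $\delta>0$, take $C$ from proposition 9. Let $F_j$ be the closure of
the set of all $(v(0),v(t'))$, where $v$ is a smooth periodic solution of
(\ref{RBO}) with $\Omega\ge j$, $|t'-t|\le1/j$, and both $(v(0),\Omega)$
and $(v(t'),\Omega)$ lie in $\cK^\infty(C)$. The portmanteau theorem gives
$\nu(F_j)\ge1-2\delta$. The compact set $\bigcap_jF_j$ therefore has
measure at least $1-2\delta$, and it consists of $t$-pairs. White noise is
almost surely regular, so $\nu$ is carried by a Borel set of $t$-pairs of
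regular potentials. By theorem 10 this set lies in the graph of $U_t$.
Hence $U_t$ is defined almost everywhere, it is measurable by the
Lusin--Suslin theorem, and $\nu$ is the law of $(\xi,U_t\xi)$. This proves
(\ref{joint}) and the invariance of white noise.

Let $(\xi,\eta,\eta')$ be a limit in law of $(v^n(0),v^n(t),v^n(t+s))$. By
(\ref{joint}) and stationarity in time, $\eta=U_t\xi$, $\eta'=U_s\eta$ and
$\eta'=U_{s+t}\xi$. This is the group law.

Finally let $t_j\to t\ne0$. Choose $n_j\to\infty$ so that the law of
$(v^{n_j}(0),v^{n_j}(t_j))$ is within $1/j$ of that of $(\xi,U_{t_j}\xi)$
in the Prokhorov metric. By (\ref{joint}),
$(\xi,U_{t_j}\xi)\to(\xi,U_t\xi)$ in law, so $U_{t_j}\xi\to U_t\xi$ in
probability. Continuity at $t=0$ follows from $U_s=U_{1+s}U_{-1}$. For
$\xi^\ell$, repeat the proof with $h_n$ constant.
\qedsymb

It remains to connect $U_t$ with the natural regularization of the Cauchy
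problem. By continuity in probability we may take $U_t\xi^\ell$ to be
jointly measurable in time and randomness. We write $v_k$ for the
coefficient of $e^{\ri hkx}$ in an $\ell$-periodic $v$.

\stat{Theorem 12}{Let $v^{\ell,N}$ solve (\ref{RBO}) with
$\Omega=2\pi N/\ell$ and initial datum $\xi^{\ell,N}$. For all
$\ell\ge2\pi$, $k\in\mathbb Z$ and $\psi\in C_c^\infty(\bR)$,
\be
\int v^{\ell,N}_k(t)\,\psi(t)\,\dd t\longrightarrow
\int(U_t\xi^\ell)_k\,\psi(t)\,\dd t\qquad(N\to\infty)
\label{first}
\ee
in probability. For every $t$, we have $U_t\xi^\ell\to U_t\xi$ in
probability in $\cX$ as $\ell\to\infty$.}

\pf We begin with the second claim. Given $\ell_n\to\infty$, use
(\ref{joint}) at fixed period to choose an admissible $N_n$, with
$\Omega_n\ge n$, for which the law of $(v^n(0),v^n(t))$ is within $1/n$ of
that of $(\xi^{\ell_n},U_t\xi^{\ell_n})$. By (\ref{joint}), the latter pair
converges in law to $(\xi,U_t\xi)$. Since $\xi^{\ell_n}\to\xi$ in
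probability, the claim follows.

For (\ref{first}) we first prove a deterministic statement. Let
$(v^n(0),\Omega_n)$ be an $\ell$-periodic, mean zero approximating sequence
for a regular $u$, and let $v^n$ solve (\ref{RBO}). We show that each
$v^n_k$ converges as a distribution in $t$.

Let $\Lambda^n_\circ$ be the renormalized Lax operator of $v^n(0)$ on the
Hardy space of the circle of length $\ell$, with normalized measure.
Writing frequencies as $\omega+hk$, with $0\le\omega<h$, identifies
$e^{\ri s\Lambda^n}$ with $e^{\ri s\omega}\otimes e^{\ri s\Lambda_\circ^n}$.
By theorem 6, $\Lambda_\circ^n$ therefore converges in the strong resolvent
sense to a self-adjoint operator.

Define $W(t)$ on the circle as in proposition 1, and let $S$ be
multiplication by $e^{\ri hx}$. From (\ref{M}) we get $M1=0$ and
$[S,M]=-\ri hS(2L+h)$. So, as in \cite{Gerard},
\[
W(t)1=1,\qquad S_t:=W(t)^*SW(t)=Se^{-\ri th(2\Lambda_\circ^n+h)} .
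\]
Put $f_0=(1+(\Lambda^n_\circ)^2)^{-1}1$, $f=W(t)f_0$ and
$g=W(t)\Lambda^n_\circ f_0$. The Fourier coefficients of $f$ and $g$ are
$\la f_0,S_t^k1\ra$ and $\la\Lambda_\circ^nf_0,S_t^k1\ra$. They converge
locally uniformly in $t$. The zeroth coefficient of $f$ is independent of
$t$ and has a positive limit. By (\ref{M}), as formal power series in
$e^{\ri hx}$,
\[
2\ri Dv^n_+=\partial_t\log f+(\ri D^2f-2\ri Dg)/f .
\]
Each coefficient on the right converges as a distribution in $t$.
Interlacing two sequences shows that $\Phi(u)=\lim\int v^n_k\psi\,\dd t$
depends only on $u$.

By proposition 9(i), it follows that the left side of (\ref{first}) tends
to $\Phi(\xi^\ell)$ in probability. The same holds for finite-gap data of
law $\nu_{h,N}$, coupled by Skorokhod's theorem so as to converge almost
surely to $\xi^\ell$. For those data, (\ref{joint}) gives
$v^n(t)\to U_t\xi^\ell$ in probability for each $t$. By (\ref{orth}) the
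variables $v^n_k(t)$ are bounded in $L^2$, so their time integrals converge
as well. This identifies $\Phi(\xi^\ell)$ with the right side of
(\ref{first}).
\qedsymb

We close by noting what has not been proved. The two limits in theorem 12
are taken in a fixed order, and the first is averaged in time. Continuity
in time is obtained in probability, not pathwise. As in \cite{GKT,KLV},
solutions are understood as limits of smooth solutions, and we give no
separate meaning to the square of $U_t\xi$. Simultaneous removal of the two
regularizations would follow from theorem 10 if the solutions $v^{\ell,N}$
were shown to satisfy proposition 9(i) at positive times.

\appendix
\section{Tangent spaces of the finite-gap manifolds}
The proof below uses only (\ref{subg}) and the law of $\cM$, so it does not
depend on the choice of $N(h)$.

\stat{Lemma A1}{For fixed $h$ and $\eps>0$, under $\nu_{h,N}$ we have
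$\bE(1-P_{kk})\lesssim N^\eps/(N-k+1)$ for $1\le k\le N$, with a constant
independent of $k$ and $N$.}

\pf Norms are taken on the unit circle, with normalized measure. Put
$\varphi=-\log Q$, so that $z\varphi'=h^{-1/2}\sum Z_jz^j$. As in the proof
of (T1), estimate (\ref{subg}) shows that $e^{\|\varphi\|_\infty}$ and
$\|\varphi\|_{H^s}$, for $s<1/2$, have all moments bounded uniformly in
$N$. Hence the same is true of $\|Q\|_{H^s}$. Let $Q_j$ be the coefficients
of $Q$. From $zQ'=-z\varphi'Q$ we get
\[
|Q_j|\le\frac\Gamma j,\qquad
\Gamma=h^{-1/2}\max_{i\le N}|Z_i|\,\sum_{i\le N}|Q_i| .
\]
Since $\sum|Q_i|\lesssim N^{1/2-s}\|Q\|_{H^s}$, every moment of $\Gamma$ is
$O(N^\eps)$ for every $\eps>0$.

In terms of $\varphi$, the tangent space consists of the functions $R/Q$,
where $R$ is a polynomial with $\deg R\le N$ and $R(0)=0$. The squared norm
of a tangent vector $F$ is $\la zF',F\ra$, and the $k$th coordinate vector
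is $z^k/\sqrt k$. Write $z^kQ=R+r$ with $r=\sum_{N-k<j\le N}Q_jz^{j+k}$.
Then $R/Q$ is tangent, so
\[
1-P_{kk}\le k^{-1}\,\|r/Q\|\,\|z(r/Q)'\| .
\]
Now $z(r/Q)'=(zr'+rz\varphi')/Q$. We have $\|zr'\|\le2N\|r\|$,
$\|r\|_\infty\le\sqrt N\|r\|$ and $\|z\varphi'\|^2=\cM/h$. Also
\[
\|r\|^2\le\Gamma^2\sum_{N-k<j\le N}j^{-2}
\le\frac{2k\,\Gamma^2}{N(N-k+1)} .
\]
Combining these bounds gives
\[
1-P_{kk}\le\frac{2\,\Gamma^2e^{2\|\varphi\|_\infty}}{N-k+1}
\Big(2+\sqrt{\cM/(hN)}\Big).
\]
Since $\bE\cM=N$, H\"older's inequality completes the proof.
\qedsymb

\end{document}
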